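\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, booktabs, titlesec}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\usepackage{thm-restate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Sm}{\mathfrak{S}_m}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\titleformat{\subsection}[runin]{\normalfont\normalsize\bfseries}{\thesubsection}{1em}{}[.]

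\title{Equations of Higher Rank Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the degrees of the equations of all varieties obtained by collapsing a completely reducible homogeneous bundle, a class that contains highest weight orbits, subspace varieties and rank varieties in Schur modules. For every complex reductive group and every representation, the prime ideal is generated in degrees at most one more than the number of nodes on an explicit path in the Dynkin diagram. For skew-symmetric subspace varieties we determine all minimal generators and answer a question of Landsberg and Ottaviani.
\end{abstract}

\section{Introduction}
The collapsing of a homogeneous vector bundle was introduced by Kempf \cite{Kem76} as a common source of many classical varieties. One starts with a representation $V$ of a connected complex reductive group $G$ and a subspace $U\subseteq V$ that is stable under a parabolic subgroup $P$, and forms the union $G\cdot U$ of all translates of $U$. Kempf showed that $G\cdot U$ is normal and Cohen--Macaulay if the unipotent radical of $P$ acts trivially on $U$. In this situation we call $G\cdot U$ a \emph{rank variety}. Examples include determinantal and Pfaffian varieties, varieties of complexes, and tensors of bounded multilinear rank; see \cite{Lor23} for a recent account.

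Two families are especially prominent. If $U$ is a highest weight line, then $G\cdot U$ is the cone over a flag variety, and a theorem of Kostant states that its ideal is generated by quadrics \cite{Gar82}. If $V=\Sch_\kappa W$ is a Schur module and $U=\Sch_\kappa F$ for an $r$-dimensional subspace $F\subseteq W$, we obtain the \emph{higher rank variety} $\Sub_r(\Sch_\kappa W)$ of Porras \cite{Por96} and Weyman \cite[Chapter 7]{Wey03}. For symmetric powers its ideal is generated by the $(r+1)$-minors of a flattening. For exterior powers this fails. Landsberg and Ottaviani \cite[Section 10.1]{LO13} point out that generators of the ideal of $\Sub_r(\bigwedge^dW)$ are known in very few cases, and they ask when minors of skew-flattenings suffice.

The parabolic subgroup is encoded by the set $K$ of nodes of the Dynkin diagram that do not belong to its Levi factor, and we write $X_{V,K}$ for the resulting rank variety (Definition \ref{def:rank}). Its ideal $\I(X_{V,K})$ is easy to describe as a representation of $G$, one degree at a time. The difficulty is to know where to stop: \emph{which degrees are needed to generate the prime ideal of a rank variety?} We show that a bound can be read off the Dynkin diagram. The \emph{support} of a dominant weight $\lambda$ is the set of nodes whose fundamental weights occur in $\lambda$. A \emph{bridge} from $\lambda$ to $K$ is a path $a_1,\ldots,a_q$ of $q\geq1$ distinct nodes such that $a_1$ is its only node in the support of $\lambda$ and $a_q$ is its only node in $K$. Let $p(V,K)$ be the largest number of nodes on a bridge from a highest weight of $V$ to $K$, or $0$ if there is no bridge.

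\begin{restatable}{theorem}{main}\label{thm:main}
For every finite-dimensional representation $V$ of $G$ and every set of nodes $K$, the prime ideal $\I(X_{V,K})$ is generated in degrees at most
\[
p(V,K)+1\;\leq\;\operatorname{rank}(G)+1.
\]
If $V=V(\lambda)$ is irreducible, it is generated by those isotypic components of $\Sym^mV^*$, for $2\leq m\leq p(V,K)+1$, whose type $V(\nu)^*$ is such that $m\lambda-\nu$ involves a simple root from $K$.
\end{restatable}

Kostant's theorem is the case where $K$ is the support of $\lambda$, so that every bridge is a single node. For $\Sub_r(\Sch_\kappa W)$ we obtain explicit generators of degree at most $r-\ell(\kappa)+2$, where $\ell(\kappa)$ is the number of rows of $\kappa$ (Corollary \ref{cor:schur}). If $G$ is simply laced and $X_{V,K}\neq V$, the bound is attained as soon as each irreducible summand of $V$ occurs at least $p(V,K)+1$ times (Proposition \ref{prop:sharp}).

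Generators have been found before for particular families, among them varieties of complexes \cite{DS81}, subspace varieties in tensor products \cite{LW07a}, and representation varieties of radical square zero algebras \cite{KL22}. The only bound for all rank varieties that we are aware of is $\dim(G/P)+1$, which comes from the geometric technique \cite[Chapter 5]{Wey03}. This number can be quadratic in the rank of $G$. For proper parabolic subgroups of $E_8$ it is at least $58$, while our bound is at most $8$. L\H{o}rincz \cite{Lor23} describes the ideal of $G\cdot Y$ for every $P$-stable subvariety $Y\subseteq U$, taking generators of $\I(G\cdot U)$ as an input. Theorem \ref{thm:main} supplies this input in characteristic zero.

The proof has two steps. We first extend Kostant's argument with the Casimir operator to a statement about a single node of the Dynkin diagram (Lemma \ref{lem:star}). We then apply it repeatedly along a bridge, using at most one new tensor factor for each node.

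For exterior powers we go further and find the minimal generators for all values of the parameters. Let $\mm$ be the homogeneous maximal ideal of the polynomial ring. We write $(\mu,1^s)$ for the partition obtained by adding $s$ boxes to the first column of $\mu$.

\begin{restatable}{theorem}{skewthm}\label{thm:skew}
Let $1\leq d\leq r<\dim W$ and let $I$ be the prime ideal of $\Sub_r(\bigwedge^dW)$. For $m\geq2$, the space of minimal generators of $I$ of degree $m$ is
\[
(I/\mm I)_m\;\cong\;\bigoplus_{t=1}^{d}\ \bigoplus_{\ell(\mu)=r-(m-1)t}\big(\Sch_{(\mu,1^{mt})}W^*\big)^{\oplus c_{m,t}(\mu)}.
\]
Here $\mu$ runs over partitions of $m(d-t)$, and $c_{m,t}(\mu)$ is the multiplicity of $\Sch_\mu$ in $\Sym^m(\bigwedge^{d-t})$ if $t$ is even, and in $\bigwedge^m(\bigwedge^{d-t})$ if $t$ is odd.
\end{restatable}

The cases $r=d$ and $d=2$ are the Pl\"ucker relations and the Pfaffians. The case $r=\dim W-1$ is accessible by the geometric technique; see \cite[Section 7.3]{Wey03}, and \cite[Section 7]{LW07b} for further examples. The answer to the question of Landsberg and Ottaviani turns out to be negative in every nontrivial case: for $d\geq2$ and $I\neq0$, the rank conditions on the skew-flattenings do not provide a single minimal generator (Corollary \ref{cor:minors}).

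The paper is organized in the following way. Section \ref{sec:rank} defines rank varieties and lists the main examples. Section \ref{sec:aligned} expresses their ideals through a multilinear condition that we call alignment, and Section \ref{sec:helly} shows that this condition can be tested on few tensor factors. Theorem \ref{thm:main} and its sharpness are proved in Section \ref{sec:equations}. Section \ref{sec:skew} proves Theorem \ref{thm:skew} and makes it fully explicit for trivectors.

\section{Rank varieties}\label{sec:rank}
We work over $\CC$. The center of $G$ acts by scalars on irreducible representations and will play no role, so we assume that $G$ is semisimple and simply connected. Fix a maximal torus and a Borel subgroup containing it. For a node $a$ of the Dynkin diagram, $\alpha_a$ is the simple root, $\omega_a$ is the fundamental weight, and $e_a,f_a$ are the raising and lowering operators. For a weight $\lambda$ and an element $\beta$ of the root lattice we use the coordinates
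\[
\lambda=\sum_a\lambda(a)\,\omega_a,\qquad \beta=\sum_a\beta[a]\,\alpha_a.
\]
Thus $\supp\lambda=\{a:\lambda(a)>0\}$ for dominant $\lambda$. For $b\neq a$ we have $\alpha_b(a)\leq0$, and $\alpha_b(a)\leq-1$ if $a$ and $b$ are adjacent. The irreducible representation with highest weight $\lambda$ is denoted by $V(\lambda)$, and $v_\lambda$ is a highest weight vector in it.

For a set of nodes $K$, let $U_K(\lambda)\subseteq V(\lambda)$ be the sum of the weight spaces with weights $\lambda-\beta$, where $\beta[k]=0$ for all $k\in K$. Let $P_K$ be the standard parabolic subgroup whose Levi factor has the simple roots outside $K$. It is well known that $U_K(\lambda)$ is the space of invariants of the unipotent radical of $P_K$, and that it is the irreducible representation of the Levi factor generated by $v_\lambda$.

\begin{definition}\label{def:rank}
Let $V=\bigoplus_jV(\lambda_j)$ and $U=\bigoplus_jU_K(\lambda_j)$. The \emph{rank variety} of the pair $(V,K)$ is
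\[
X_{V,K}=G\cdot U\subseteq V.
\]
\end{definition}

As the image of the proper map $G\times_{P_K}U\to V$, the set $X_{V,K}$ is a closed irreducible cone, so its ideal is prime. The definition covers all of Kempf's varieties. Indeed, a $P_K$-submodule of $V$ on which the unipotent radical acts trivially is the space $U$ attached to some $G$-submodule of $V$, and that submodule is cut out by linear forms.

\subsection{Rank varieties in Schur modules}\label{sec:schur}
Let $G=\SL(W)$ with $\dim W=n$ and nodes $1,\ldots,n-1$. Let $\kappa$ be a partition with $1\leq\ell(\kappa)\leq r<n$, and take $V=\Sch_\kappa W$ and $K=\{r\}$. Then $U=\Sch_\kappa\CC^r$, and therefore
\[
X_{V,K}=\Sub_r(\Sch_\kappa W)=\{x\in\Sch_\kappa W: x\in\Sch_\kappa F\text{ for some }F\subseteq W\text{ with }\dim F=r\}.
\]
The largest node in the support of $\kappa$ is $\ell(\kappa)$. Hence the only bridge is $\ell(\kappa),\ell(\kappa)+1,\ldots,r$, and $p(V,K)=r-\ell(\kappa)+1$.

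\subsection{Further examples}\label{sec:examples}
We record three more families.
\begin{enumerate}
\item Let $G=\prod_i\SL(W_i)$ act on $V=\bigotimes_iW_i$, and let $K$ contain the node $r_i$ of the $i$th factor. Then $X_{V,K}$ consists of the tensors of multilinear rank at most $(r_i)_i$, and $p(V,K)=\max_ir_i$.
\item Let $V=\bigwedge^dW$ and $K=\{c,r\}$ with $1\leq c\leq d\leq r<n$. Then $X_{V,K}$ consists of the elements $w_1\wedge\cdots\wedge w_c\wedge y$, where $w_i\in F$ and $y\in\bigwedge^{d-c}F$ for some $r$-dimensional $F\subseteq W$. In quantum chemistry these are called complete active space wave functions. Here $p(V,K)\leq\max(r-d,d-c)+1$.
\item Let $V$ be a half-spin representation of $\operatorname{Spin}(2n)$ and $K=\{k\}$ with $1\leq k\leq n-2$. Then $X_{V,K}$ consists of the spinors annihilated by some isotropic $k$-plane, that is, of nullity at least $k$ \cite{TT94}. The only bridge passes from the spin node through $n-2,n-3,\ldots,k$, so $p(V,K)=n-k$.
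\end{enumerate}

\section{Aligned tensors}\label{sec:aligned}
In this section we replace polynomials on $V$ by multilinear forms. Fix dominant weights $\lambda_1,\ldots,\lambda_m$ and put $M=V(\lambda_1)\otimes\cdots\otimes V(\lambda_m)$. For $S\subseteq[m]=\{1,\ldots,m\}$ we write
\[
\lambda_S=\sum_{i\in S}\lambda_i,\qquad M_S=\bigotimes_{i\in S}V(\lambda_i),\qquad U_S=\bigotimes_{i\in S}U_K(\lambda_i).
\]
The \emph{$S$-action} of $G$ on $M=M_S\otimes M_{[m]\setminus S}$ is the action on the factor $M_S$ alone. Let $\pi_S^\nu:M\to M$ be the projection onto the isotypic component of type $V(\nu)$ for the $S$-action. If $\pi_S^\nu\neq0$, then $\lambda_S-\nu$ is a nonnegative integer combination of simple roots, which we call the \emph{defect} of this component.

The map $\pi_S^\nu$ is a $G$-endomorphism of $M_S$ tensored with an identity map. It therefore commutes with the $S'$-action whenever $S\subseteq S'$, and so
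\begin{equation}\label{eq:commute}
\pi_S^\nu\,\pi_{S'}^{\nu'}=\pi_{S'}^{\nu'}\,\pi_S^\nu\qquad\text{for }S\subseteq S'.
\end{equation}

\begin{definition}
Let $a$ be a node. A tensor $v\in M$ is \emph{$a$-aligned on $S$} if $\pi_S^\nu v=0$ whenever $(\lambda_S-\nu)[a]>0$. We denote by $A_K(S)\subseteq M$ the space of tensors that are $k$-aligned on $S$ for all $k\in K$.
\end{definition}

Each $A_K(S)$ is a submodule for the action of $G$ on all of $M$. The next lemma explains the terminology: aligned tensors are sums of products whose factors in $S$ lie in a common translate of the subspaces $U_K(\lambda_i)$.

\begin{lemma}\label{lem:span}
We have $A_K(S)=\operatorname{span}(G\cdot U_S)\otimes M_{[m]\setminus S}$. In particular, $A_K(S')\subseteq A_K(S)$ whenever $S\subseteq S'$.
\end{lemma}
\begin{proof}
The space $U_S$ is the sum of the weight spaces of $M_S$ with weights $\lambda_S-\beta$, where $\beta[k]=0$ for all $k\in K$. If the defect of an irreducible submodule of $M_S$ vanishes on $K$, then its highest weight vector lies in $U_S$, so the submodule lies in $\operatorname{span}(G\cdot U_S)$. If the defect is positive at some $k\in K$, then none of its weights occurs in $U_S$, so $U_S$ projects to zero in that isotypic component. This proves the formula, and the inclusion follows from it.
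\end{proof}

We now return to a representation $V=V_1\oplus\cdots\oplus V_N$ with irreducible summands $V_j$. The variety $X_{V,K}$ is preserved by rescaling any one summand, so its ideal is homogeneous for the corresponding $\mathbb N^N$-grading. Fix a multidegree of total degree $m$, and choose a sequence $j_1,\ldots,j_m$ in which every index occurs as often as the multidegree prescribes. Put $M=V_{j_1}\otimes\cdots\otimes V_{j_m}$. A linear form $\varphi\in M^*$ defines a polynomial
\[
f_\varphi(x_1,\ldots,x_N)=\varphi(x_{j_1}\otimes\cdots\otimes x_{j_m}),\qquad x_j\in V_j,
\]
and $\varphi\mapsto f_\varphi$ is an equivariant surjection onto the polynomials of this multidegree. The following is a multilinear form of the known description of the coordinate ring of a rank variety \cite{Kem76,Por96}.

\begin{proposition}\label{prop:ideal}
The part of $\I(X_{V,K})$ in the given multidegree is $\{f_\varphi:\varphi\in A_K([m])^\perp\}$.
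\end{proposition}
\begin{proof}
For $x\in X_{V,K}$, the tensor $x_{j_1}\otimes\cdots\otimes x_{j_m}$ lies in $A_K([m])$ by Lemma \ref{lem:span}. This gives one inclusion. Conversely, suppose that $f$ vanishes on $X_{V,K}$, and let $\varphi$ be its full polarization, normalized so that $f=f_\varphi$. For each $g\in G$, the restriction of $f$ to the linear space $gU$ is zero. Polarization commutes with this restriction, so $\varphi$ vanishes on $gU_{[m]}$. By Lemma \ref{lem:span} it vanishes on $A_K([m])$.
\end{proof}

\subsection{The Casimir operator}
Let $(\cdot,\cdot)$ be the inner product on weights induced by the Killing form, and let $\{\xi_s\}$ and $\{\xi^s\}$ be dual bases of the Lie algebra of $G$. On a tensor product of representations, let $\Omega_{ij}$ be the operator $\sum_s\xi_s\otimes\xi^s$ acting on the factors $i$ and $j$.

The Casimir element acts on $V(\nu)$ by the scalar $c(\nu)=(\nu,\nu+2\rho)$, where $\rho=\sum_a\omega_a$. Hence $\sum_s\xi_s\otimes\xi^s$ acts on a summand $V(\nu)$ of $V(\lambda)\otimes V(\mu)$ by
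\begin{equation}\label{eq:casimir}
\tfrac12\big(c(\nu)-c(\lambda)-c(\mu)\big)=(\lambda,\mu)-\tfrac12(\lambda+\mu-\nu,\ \lambda+\mu+\nu+2\rho).
\end{equation}
This number is at most $(\lambda,\mu)$, with equality exactly when $\nu=\lambda+\mu$. That observation, together with the fact that the operators $\Omega_{ij}$ can be added over pairs of factors, is the basis of Kostant's theorem; see \cite{Gar82} and also \cite{Lic82}. In the presence of a fundamental representation, the same operators detect alignment at a single node.

\begin{lemma}\label{lem:casimir}
Let $\lambda_0=\omega_a$. A tensor $v\in V(\lambda_0)\otimes V(\lambda_1)\otimes\cdots\otimes V(\lambda_m)$ is $a$-aligned on $\{0,1,\ldots,m\}$ if and only if
\[
\sum_{i=1}^m\Omega_{0i}\,v=\sum_{i=1}^m(\omega_a,\lambda_i)\,v.
\]
\end{lemma}
\begin{proof}
Put $\lambda=\lambda_{[m]}$. Decompose $M_{[m]}$ into irreducible summands $V(\mu)$, and then decompose each $V(\omega_a)\otimes V(\mu)$ into irreducible summands $V(\nu)$. By \eqref{eq:casimir}, the operator $\sum_i\Omega_{0i}$ acts on such a summand by a scalar $\theta$ with
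\[
\theta\leq(\omega_a,\mu)\leq(\omega_a,\lambda).
\]
Both inequalities are equalities exactly when
\begin{equation}\label{eq:top}
\nu=\omega_a+\mu\qquad\text{and}\qquad(\lambda-\mu)[a]=0.
\end{equation}
It remains to see that \eqref{eq:top} holds if and only if the defect $\omega_a+\lambda-\nu$ vanishes at $a$. Clearly \eqref{eq:top} implies this. Conversely, the defect is the sum of $\lambda-\mu$ and $\omega_a+\mu-\nu$, both of which have nonnegative coefficients. If it vanishes at $a$, then so do both terms. The highest weight vector of $V(\nu)$ then lies in $U_{\{a\}}(\omega_a)\otimes V(\mu)$. Since $f_bv_{\omega_a}=0$ for $b\neq a$, the space $U_{\{a\}}(\omega_a)$ is the line spanned by $v_{\omega_a}$. The highest weight vector is therefore $v_{\omega_a}\otimes u$ for some $u\in V(\mu)$, and $u$ must be killed by every $e_b$. Thus $\nu=\omega_a+\mu$.
\end{proof}

\section{Alignment is detected on few factors}\label{sec:helly}
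We keep the notation $M=V(\lambda_1)\otimes\cdots\otimes V(\lambda_m)$. The goal of this section is to show that a tensor which is aligned on all small subsets of $[m]$ is aligned on $[m]$. We begin with a criterion that applies once some group of factors has a highest weight whose support contains the node in question.

\begin{lemma}\label{lem:star}
Let $S\subseteq[m]$ be nonempty, and let $v\in M$ satisfy $v=\pi_S^\mu v$ for a dominant weight $\mu$ with $\mu(a)>0$. If $v$ is $a$-aligned on $S\cup\{i\}$ for every $i\in[m]$, then $v$ is $a$-aligned on $[m]$.
\end{lemma}
\begin{proof}
We may assume $v\neq0$. Taking $i\in S$ shows that $v$ is $a$-aligned on $S$, so
\begin{equation}\label{eq:nodefect}
(\lambda_S-\mu)[a]=0.
\end{equation}
Write the isotypic component of $M_S$ of type $V(\mu)$ as a direct sum of copies of $V(\mu)$. This splits $v$ into components that lie in $V(\mu)\otimes M_{[m]\setminus S}$, and the splitting is equivariant for the $S'$-action whenever $S'\supseteq S$. We may therefore treat each component separately and assume $v\in V(\mu)\otimes M_{[m]\setminus S}$.

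Since $\mu(a)>0$, the weight $\mu-\omega_a$ is dominant, and there is an equivariant embedding $V(\mu)\hookrightarrow V(\omega_a)\otimes V(\mu-\omega_a)$. Let
\[
w\in V(\omega_a)\otimes V(\mu-\omega_a)\otimes M_{[m]\setminus S}
\]
be the image of $v$, and label the two new factors $0$ and $0'$. Let $T\subseteq[m]\setminus S$. The isotypic types that occur in $v$ for the $(S\cup T)$-action are those that occur in $w$ for the $(\{0,0'\}\cup T)$-action. The corresponding defects differ by $\lambda_S-\mu$. By \eqref{eq:nodefect}, the tensor $v$ is $a$-aligned on $S\cup T$ if and only if $w$ is $a$-aligned on $\{0,0'\}\cup T$.

Thus $w$ is $a$-aligned on $\{0,0'\}$ and on $\{0,0',i\}$ for all $i\in[m]\setminus S$. By Lemma \ref{lem:span} it is also $a$-aligned on each $\{0,i\}$. Lemma \ref{lem:casimir}, applied to these pairs of factors, gives
\[
\Omega_{00'}\,w=(\omega_a,\mu-\omega_a)\,w\qquad\text{and}\qquad\Omega_{0i}\,w=(\omega_a,\lambda_i)\,w\quad\text{for }i\in[m]\setminus S.
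\]
We add these equations and apply Lemma \ref{lem:casimir} in the other direction. It follows that $w$ is $a$-aligned on the set of all its factors, and so $v$ is $a$-aligned on $[m]$.
\end{proof}

A node $k\in K$ need not lie in the support of any $\lambda_i$, so the lemma may not apply to it directly. However, a positive defect at one node forces either a positive defect or a positive weight coordinate at every adjacent node. This lets us reach $k$ along a bridge.

\begin{theorem}\label{thm:helly}
Let $p\geq0$, and suppose that every bridge from one of $\lambda_1,\ldots,\lambda_m$ to $K$ has at most $p$ nodes. Then
\[
A_K([m])=\bigcap_{S\subseteq[m],\ |S|\leq p+1}A_K(S).
\]
\end{theorem}
\begin{proof}
The inclusion $\subseteq$ is part of Lemma \ref{lem:span}. Suppose that it is strict. The right-hand side is a $G$-submodule of $M$, so it contains a nonzero tensor $v$ with $v=\pi_{[m]}^\nu v$ whose defect $\beta=\lambda_{[m]}-\nu$ is positive at some node $k\in K$.

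We first find a bridge on which $\beta$ is positive. Let $J$ be the connected component of $\{a:\beta[a]>0\}$ that contains $k$, and put $\beta_J=\sum_{a\in J}\beta[a]\alpha_a$. No node occurring in $\beta-\beta_J$ is adjacent to $J$, so $(\beta,\beta_J)=(\beta_J,\beta_J)>0$. Since $\nu$ is dominant,
\[
(\lambda_{[m]},\beta_J)=(\nu,\beta_J)+(\beta,\beta_J)>0.
\]
Hence $J$ meets $\supp\lambda_{[m]}$. Let $a_1,\ldots,a_q$ be a shortest path in $J$ from $\supp\lambda_{[m]}$ to $K$, and choose $i_0$ with $a_1\in\supp\lambda_{i_0}$. By minimality this path is a bridge from $\lambda_{i_0}$ to $K$, so $q\leq p$.

Put $S_0=\{i_0\}$, $\mu_0=\lambda_{i_0}$ and $v_0=v$, so that $v_0=\pi_{S_0}^{\mu_0}v_0$. For $j=1,\ldots,q$ we construct a set $S_j\supseteq S_{j-1}$ and a dominant weight $\mu_j$ such that
\begin{equation}\label{eq:induction}
|S_j|\leq j+1,\qquad v_j:=\pi_{S_j}^{\mu_j}v_{j-1}\neq0,\qquad(\lambda_{S_j}-\mu_j)[a_j]>0.
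\end{equation}
Suppose that this has been done up to $j-1$, and write $a=a_j$ and $\gamma=\lambda_{S_{j-1}}-\mu_{j-1}$. If $\gamma[a]>0$, we take $S_j=S_{j-1}$ and $\mu_j=\mu_{j-1}$.

Now assume $\gamma[a]=0$. We claim that $\mu_{j-1}(a)>0$. For $j=1$ this holds by the choice of $i_0$. For $j>1$ the node $a_{j-1}$ is adjacent to $a$, and therefore
\[
\mu_{j-1}(a)=\lambda_{S_{j-1}}(a)-\sum_{b\neq a}\gamma[b]\,\alpha_b(a)\geq\gamma[a_{j-1}]>0.
\]
By \eqref{eq:commute} we have $v_{j-1}=\pi_{[m]}^\nu v_{j-1}$. As $v_{j-1}\neq0$ and $\beta[a]>0$, the tensor $v_{j-1}$ is not $a$-aligned on $[m]$. Lemma \ref{lem:star}, applied to $v_{j-1}$, $S_{j-1}$ and $\mu_{j-1}$, yields an index $i$ such that $v_{j-1}$ is not $a$-aligned on $S_j:=S_{j-1}\cup\{i\}$. This means that there is a weight $\mu_j$ satisfying \eqref{eq:induction}.

At the end we have $v_q=\pi_{S_q}^{\mu_q}\cdots\pi_{S_1}^{\mu_1}v\neq0$. The sets $S_j$ are nested, so these projections commute by \eqref{eq:commute}, and hence $\pi_{S_q}^{\mu_q}v\neq0$. The defect $\lambda_{S_q}-\mu_q$ is positive at $a_q\in K$. Thus $v\notin A_K(S_q)$ although $|S_q|\leq p+1$, which contradicts the choice of $v$.
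\end{proof}

\begin{example}
Let $M=W^{\otimes m}$ and $K=\{r\}$, so that the bridge is $1,2,\ldots,r$. A component $\Sch_\mu W$ has positive defect at the node $j$ exactly when $\mu$ has more than $j$ rows. Hence \eqref{eq:induction} forces $|S_j|=j+1$ and $\mu_j=(1^{j+1})$. In this case the proof enlarges a nonzero antisymmetrization of $v$ by one factor at a time, until it involves $r+1$ factors. Through Proposition \ref{prop:ideal}, this recovers the fact that the $(r+1)$-minors generate the ideal of matrices of rank at most $r$.
\end{example}

\section{Equations of rank varieties}\label{sec:equations}
We now dualize Theorem \ref{thm:helly} to obtain our first main result.

\main*
\begin{proof}
Put $p=p(V,K)$. The nodes of a bridge are distinct, so $p\leq\operatorname{rank}(G)$. Let $f\in\I(X_{V,K})$ be multihomogeneous of total degree $m$. By Proposition \ref{prop:ideal} we have $f=f_\varphi$ with $\varphi\in A_K([m])^\perp$. Theorem \ref{thm:helly} and Lemma \ref{lem:span} give
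\[
A_K([m])^\perp=\sum_{|S|\leq p+1}A_K(S)^\perp=\sum_{|S|\leq p+1}(G\cdot U_S)^\perp\otimes M_{[m]\setminus S}^*.
\]
So $\varphi$ is a sum of tensors $\psi\otimes\chi$, where $\psi\in M_S^*$ vanishes on $G\cdot U_S$ and $|S|\leq p+1$. We have $f_{\psi\otimes\chi}=f_\psi f_\chi$, and $f_\psi$ is an element of $\I(X_{V,K})$ of degree $|S|$ by Proposition \ref{prop:ideal}. This proves the degree bound.

If $V=V(\lambda)$, then $A_K([m])^\perp$ is the sum of the isotypic components of $(V^*)^{\otimes m}$ of type $V(\nu)^*$ with $(m\lambda-\nu)[k]>0$ for some $k\in K$. Its image in $\Sym^mV^*$ is the sum of the isotypic components of the same types. There are no such components for $m\leq1$.
\end{proof}

For Schur modules the generators can be written down directly. Let $\kappa$ be a partition of $d$ and fix an equivariant embedding $\Sch_\kappa W\subseteq W^{\otimes d}$. For $T\subseteq[md]$, let $\Alt_T$ be the operator on $W^{\otimes md}$ that antisymmetrizes the positions in $T$.

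\begin{corollary}\label{cor:schur}
Let $1\leq\ell(\kappa)\leq r<\dim W$. The prime ideal of $\Sub_r(\Sch_\kappa W)$ is generated by the coordinates of the tensors
\[
\Alt_T(x^{\otimes m}),\qquad m\leq r-\ell(\kappa)+2,\quad T\subseteq[md],\quad|T|=r+1,
\]
regarded as polynomials in $x\in\Sch_\kappa W$.
\end{corollary}
\begin{proof}
The defect of a component $\Sch_\nu W$ of $M=(\Sch_\kappa W)^{\otimes m}$ at the node $r$ is $\nu_{r+1}+\nu_{r+2}+\cdots$. So $A_{\{r\}}([m])$ is the sum of the components with at most $r$ rows. In the Specht module of shape $\nu$, the common kernel of the operators $\Alt_T$ with $|T|=r+1$ is a submodule, and it is the whole module exactly when $\ell(\nu)\leq r$. By Schur--Weyl duality, $A_{\{r\}}([m])$ is therefore the common kernel of these operators on $M$. By Proposition \ref{prop:ideal}, the coordinates of the tensors $\Alt_T(x^{\otimes m})$ span the ideal in degree $m$. Now apply Theorem \ref{thm:main} with the value of $p(V,K)$ from Section \ref{sec:schur}.
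\end{proof}

Since $T$ meets at most $r+1$ copies of $x$, Schur--Weyl duality alone gives the degree bound $r+1$. The improvement to $r-\ell(\kappa)+2$ is what will rule out minors in Corollary \ref{cor:minors}.

\begin{corollary}
The prime ideals of the three families in Section \ref{sec:examples} are generated in degrees at most $\max_ir_i+1$, $\max(r-d,d-c)+2$, and $n-k+1$, respectively.
\end{corollary}

\begin{remark}
The first of these bounds is contained in \cite[Theorem 3.1]{LW07a}.
\end{remark}

Finally, we show that Theorem \ref{thm:main} cannot be improved for simply laced groups unless the multiplicities in $V$ are taken into account.

\begin{proposition}\label{prop:sharp}
Let $a_1,\ldots,a_q$ be a bridge from $\lambda$ to $K$ that contains no multiple edge, and suppose that $V$ contains $q+1$ copies of $V(\lambda)$. Then $X_{V,K}$ is not cut out by polynomials of degree at most $q$, even as a set.
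\end{proposition}
\begin{proof}
The bridge is a diagram of type $A_q$ and defines a subgroup $H\cong\SL_{q+1}$ of $G$. Put $c=\lambda(a_1)$. The $H$-submodule of $V(\lambda)$ generated by $v_\lambda$ is $Y\cong\Sym^c\CC^{q+1}$. In terms of the standard basis $y_1,\ldots,y_{q+1}$, the vector $y_j^c$ has weight $\lambda-c(\alpha_{a_1}+\cdots+\alpha_{a_{j-1}})$. Since $a_q$ is the only node of the bridge in $K$, we have $\Sym^c\langle y_1,\ldots,y_q\rangle\subseteq U_K(\lambda)$. Consider the point
\[
x=(y_1^c,\ldots,y_{q+1}^c)\in V(\lambda)^{\oplus(q+1)}\subseteq V.
\]
Any $q$ of the vectors $y_j$ can be moved into $\langle y_1,\ldots,y_q\rangle$ by an element of $H$. So replacing any one entry of $x$ by zero gives a point of $X_{V,K}$. A multihomogeneous polynomial of degree at most $q$ does not involve all $q+1$ entries. Hence every element of $\I(X_{V,K})$ of degree at most $q$ vanishes at $x$.

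Suppose that $x\in X_{V,K}$. Then $u=y_1^c\otimes\cdots\otimes y_{q+1}^c$ lies in $A_K([q+1])$, and so does its projection $z$ to the $H$-invariants of $Y^{\otimes(q+1)}$. We have $z\neq0$, because the invariant linear form given by $\det^c$ takes the value $1$ on $u$. The operators $e_b$ with $b$ on the bridge kill $z$ by invariance, and the other $e_b$ kill all of $Y$ for weight reasons. So $z$ is a highest weight vector for $G$, of the same weight as $u$. Its defect at $a_q$ is $c>0$, a contradiction.
\end{proof}

\section{Minimal generators of skew-symmetric subspace varieties}\label{sec:skew}
Throughout this section $1\leq d\leq r<\dim W$, and $I$ is the ideal of $\Sub_r(\bigwedge^dW)$. We fix $m\geq2$, put $M=(\bigwedge^dW)^{\otimes m}$, and abbreviate $A_{\{r\}}(S)$ to $A(S)$. As in the proof of Corollary \ref{cor:schur}, the space $A(S)$ is the sum of the isotypic components for the $S$-action that have at most $r$ rows. We will turn this bound on the number of rows into a divisibility condition.

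The first tool is skew Howe duality \cite[Theorem 4.1.1]{How95}. It states that
\begin{equation}\label{eq:howe}
\textstyle\bigwedge(W\otimes\CC^m)\cong\bigoplus_\nu\Sch_\nu W\otimes\Sch_{\nu'}\CC^m
\end{equation}
as a representation of $\GL(W)\times\GL_m$, where $\nu'$ is the transpose of $\nu$. The space $M$ is the $\GL_m$-weight space of weight $(d,\ldots,d)$ on the left. Permutation matrices act on it by permuting the tensor factors and multiplying by $\operatorname{sgn}^d$. Let the symmetric group $\Sm$ act on $M$ by plain permutation of the factors. For $\ell(\nu)\leq\dim W$ we get an isomorphism of $\Sm$-modules
\begin{equation}\label{eq:mult}
\textstyle\operatorname{Hom}_{\GL(W)}\big(\Sch_\nu W,(\bigwedge^dW)^{\otimes m}\big)\cong(\Sch_{\nu'}\CC^m)_{(d,\ldots,d)}\otimes\operatorname{sgn}^d.
\end{equation}
This formula also holds for $d=0$.

The second tool is the standard polynomial model of the representations of $\GL_m$ \cite[Chapter 2]{How95}. Let $(z_{ji})$ be an $m\times m$ matrix of variables, and let $\GL_m$ act so that each row spans a copy of $\CC^m$. For $\sigma\in\mathbb Z^m$, let $E(\sigma)$ be the space of polynomials that are homogeneous of degree $\sigma_j$ in the $j$th row for all $j$, and that do not change when a multiple of a row is added to a later row. Then $E(\sigma)\cong\Sch_\sigma\CC^m$ if $\sigma$ is a partition, and $E(\sigma)=0$ otherwise. We write $z_i=z_{1i}$ and $\varepsilon=(1,0,\ldots,0)$, so that $z_i\in E(\varepsilon)$. Let $H_i\cong\GL_{m-1}$ be the subgroup of $\GL_m$ acting on the coordinates in $[m]\setminus\{i\}$.

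\begin{lemma}\label{lem:divisible}
Let $\sigma$ be a partition with at most $m$ rows and let $t\geq1$. The sum of the irreducible $H_i$-submodules of $E(\sigma)$ whose highest weight $\theta$ satisfies $\theta_1\leq\sigma_1-t$ is $z_i^t\,E(\sigma-t\varepsilon)$. Moreover,
\[
\bigcap_{i=1}^mz_i^t\,E(\sigma-t\varepsilon)=(z_1\cdots z_m)^t\,E(\sigma-mt\varepsilon).
\]
\end{lemma}
\begin{proof}
By the branching rule \cite[Theorem 8.1.1]{GW09}, the restriction of $E(\sigma)$ to $H_i$ is multiplicity free, and its highest weights are the $\theta$ that interlace $\sigma$:
\[
\sigma_1\geq\theta_1\geq\sigma_2\geq\cdots\geq\theta_{m-1}\geq\sigma_m.
\]
If $\sigma_1-t<\sigma_2$, then both spaces in the first claim are zero. Otherwise, the weights interlacing $\sigma-t\varepsilon$ are exactly the weights interlacing $\sigma$ that satisfy $\theta_1\leq\sigma_1-t$. Multiplication by $z_i^t$ is an injective $H_i$-equivariant map $E(\sigma-t\varepsilon)\to E(\sigma)$, so the first claim follows.

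A polynomial in the intersection is divisible by each $z_i^t$, and hence by $(z_1\cdots z_m)^t$. The row operations fix the first row, so the quotient is again invariant under them and lies in $E(\sigma-mt\varepsilon)$. The reverse inclusion is clear.
\end{proof}

We can now prove our second main result.

\skewthm*
\begin{proof}
Put $D=\bigcap_{i=1}^mA([m]\setminus\{i\})$. This space contains $A([m])$ and is stable under $\GL(W)\times\Sm$. The dual of the space of polynomials of degree $m$ is $M^{\Sm}$, where a symmetric tensor $v$ pairs with $f_\varphi$ to give $\varphi(v)$. By Proposition \ref{prop:ideal}, the annihilator of $I_m$ is $A([m])^{\Sm}$. The same proposition in degree $m-1$ shows that
\[
(\mm I)_m=\{f_\varphi:\varphi\in A([m-1])^\perp\}.
\]
The annihilator of this space is $M^{\Sm}\cap A([m-1])$, which equals $D^{\Sm}$ by symmetry. Therefore
\begin{equation}\label{eq:generators}
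(I/\mm I)_m^*\cong\big(D/A([m])\big)^{\Sm}.
\end{equation}

The space $A([m])$ is the sum of the isotypic components of $M$ with at most $r$ rows. So we must find the multiplicity of $\Sch_\nu W$ in $D^{\Sm}$ when $\ell(\nu)=r+t\leq\dim W$ with $t\geq1$. By \eqref{eq:mult} we may assume that $\sigma=\nu'$ has at most $m$ rows. Note that $\sigma_1=r+t$.

Fix $i$ and put $S=[m]\setminus\{i\}$. Write $\bigwedge(W\otimes\CC^m)=\bigwedge(W\otimes\CC^S)\otimes\bigwedge W$ and apply \eqref{eq:howe} to the first factor. We see that the isotypic component of type $\Sch_\eta W$ for the $S$-action coincides with the $H_i$-isotypic component of highest weight $\theta=\eta'$. The condition $\ell(\eta)\leq r$ reads $\theta_1\leq\sigma_1-t$. By Lemma \ref{lem:divisible}, the isomorphism \eqref{eq:mult} identifies $\operatorname{Hom}_{\GL(W)}(\Sch_\nu W,A(S))$ with the $(d,\ldots,d)$-weight space of $z_i^tE(\sigma-t\varepsilon)$. Intersecting over all $i$, and using that $z_1\cdots z_m$ has weight $(1,\ldots,1)$ and is fixed by permutation matrices, we obtain an isomorphism of $\Sm$-modules
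\begin{equation}\label{eq:Dnu}
\operatorname{Hom}_{\GL(W)}(\Sch_\nu W,D)\cong E(\sigma-mt\varepsilon)_{(d-t,\ldots,d-t)}\otimes\operatorname{sgn}^d.
\end{equation}

The right-hand side is zero unless $t\leq d$ and $\sigma-mt\varepsilon=\mu'$ for a partition $\mu$ of $m(d-t)$. The latter condition says that $\nu=(\mu,1^{mt})$ and $\ell(\mu)=r-(m-1)t$. In this case we apply \eqref{eq:mult} with $\mu$ and $d-t$ in place of $\nu$ and $d$, and \eqref{eq:Dnu} becomes
\[
\textstyle\operatorname{Hom}_{\GL(W)}(\Sch_\nu W,D)\cong\operatorname{Hom}_{\GL(W)}\big(\Sch_\mu W,(\bigwedge^{d-t}W)^{\otimes m}\big)\otimes\operatorname{sgn}^t.
\]
The $\Sm$-invariants of this space have dimension $c_{m,t}(\mu)$. Together with \eqref{eq:generators}, this proves the formula. Terms in which $(\mu,1^{mt})$ has more than $\dim W$ rows are zero.
\end{proof}

\begin{example}\label{ex:classical}
Every $\mu$ with $c_{m,t}(\mu)\neq0$ has at least $d-t$ rows. For $r=d$ this forces $m=2$ and $\mu=(2^{d-t})$, which occurs once in $\Sym^2(\bigwedge^{d-t})$ and does not occur in $\bigwedge^2(\bigwedge^{d-t})$. We recover the Pl\"ucker relations $\Sch_{(2^{d-t},1^{2t})}W^*$ with $t\geq2$ even. For $d=2$, the term $t=1$ contributes when $r=2m-1$ and the term $t=2$ contributes when $r=2m-2$. In both cases we get the Pfaffians $\bigwedge^{2m}W^*$ of degree $m=\lfloor r/2\rfloor+1$.
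\end{example}

\subsection{Minors of skew-flattenings}
For $x\in\bigwedge^dW$ and $1\leq j\leq d-1$, the $j$th \emph{skew-flattening} of $x$ is the contraction map $\bigwedge^jW^*\to\bigwedge^{d-j}W$. Let $h_j$ be its largest rank on $\Sub_r(\bigwedge^dW)$. Let $I_{\mathrm{flat}}\subseteq I$ be the ideal generated by the $(h_j+1)$-minors of the $j$th skew-flattening, for all $j$. The following answers the question in \cite[Section 10.1]{LO13}.

\begin{corollary}\label{cor:minors}
If $d\geq2$, then $I_{\mathrm{flat}}\subseteq\mm I$. In particular, the minors of the skew-flattenings generate $I$ only when $\Sub_r(\bigwedge^dW)$ is all of $\bigwedge^dW$.
\end{corollary}
\begin{proof}
It suffices to show that $I$ is generated in degrees at most $h_j$ for each $j$. For $d=2$ we have $h_1=2\lfloor r/2\rfloor\geq\lfloor r/2\rfloor+1$, so this follows from Example \ref{ex:classical}.

Let $d\geq3$, and let $w_1,\ldots,w_r\in W$ be linearly independent. Choose a bivector $y$ of the largest possible rank $s$ in $\bigwedge^2\langle w_{d-1},\ldots,w_r\rangle$, so that $s\geq r-d+1$. Consider the point $x=w_1\wedge\cdots\wedge w_{d-2}\wedge y$ of $\Sub_r(\bigwedge^dW)$. Its factors involve disjoint sets of basis vectors. Hence the space of all contractions of $x$ is the tensor product of the corresponding spaces for the factors, and the rank of the $j$th skew-flattening is the coefficient of $u^j$ in
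\[
(1+u)^{d-2}(1+su+u^2).
\]
For $1\leq j\leq d-1$ this coefficient is at least $s+1$. Thus $h_j\geq r-d+2$, and Corollary \ref{cor:schur} applies. The last statement follows from the graded Nakayama lemma.
\end{proof}

\subsection{Trivectors}
For $d=3$ all plethysms in Theorem \ref{thm:skew} are known. For a partition $b=(b_1>\cdots>b_s>0)$ into distinct parts, let $\mu(b)$ be the partition with Frobenius symbol $(b_1-1,\ldots,b_s-1\mid b_1,\ldots,b_s)$. It has $b_1+1$ rows, and $\bigwedge^m(\bigwedge^2)$ is the direct sum of the $\Sch_{\mu(b)}$ with $|b|=m$ \cite[Chapter I, Section 8]{Mac95}.

\begin{corollary}\label{cor:trivectors}
Let $3\leq r<\dim W$. The ideal of $\Sub_r(\bigwedge^3W)$ is minimally generated by one copy of each of the following modules:
\begin{enumerate}
\item $\Sch_{(\mu(b),1^m)}W^*$ in degree $m=|b|$, for every partition $b$ into distinct parts with $b_1+|b|=r$;
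\item $\Sch_{(m,1^{2m})}W^*$ in degree $m=(r+1)/2$, if $r$ is odd and $\dim W\geq r+2$.
\end{enumerate}
\end{corollary}
\begin{proof}
For $t=1$, the condition $\ell(\mu(b))=r-(m-1)$ reads $b_1+m=r$. For $t=2$ the only partition is $\mu=(m)$, and the condition reads $r=2m-1$. The resulting shape has $r+2$ rows. For $t=3$ there is no contribution, because $\bigwedge^m\CC=0$ for $m\geq2$. There are no linear equations since $r\geq d$.
\end{proof}

Table \ref{tab:trivectors} lists the first cases. The cubics for $r=6$ are the ones that appear in \cite[Theorem 7.1]{LW07b}.

\begin{table}[h!]
\centering
\begin{tabular}{@{}cll@{}}
\toprule
$r$ & partitions $\nu$ & degrees\\
\midrule
$3,\,4$ & $(2,1^4)$ & $2$\\
$5$ & $(2^3,1^3)$, \ $(3,1^6)$ & $3,\ 3$\\
$6$ & $(3,1^6)$ & $3$\\
$7$ & $(3,2^2,1^5)$, \ $(4,1^8)$ & $4,\ 4$\\
$8$ & $(4,1^8)$, \ $(3^2,2^2,1^5)$ & $4,\ 5$\\
$9$ & $(4,2^2,1^7)$, \ $(5,1^{10})$, \ $(3^4,1^6)$ & $5,\ 5,\ 6$\\
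\bottomrule
\end{tabular}
\caption{The modules $\Sch_\nu W^*$ that minimally generate the ideal of $\Sub_r(\bigwedge^3W)$ when $\dim W\geq r+2$.}
\label{tab:trivectors}
\end{table}

\begin{thebibliography}{LW07b}

\bibitem[DS81]{DS81} C.~De Concini and E.~Strickland. On the variety of complexes. \emph{Adv. Math.} 41 (1981), 57--77.

\bibitem[Gar82]{Gar82} D.~Garfinkle. \emph{A new construction of the Joseph ideal}. PhD thesis, Massachusetts Institute of Technology, 1982.

\bibitem[GW09]{GW09} R.~Goodman and N.~R.~Wallach. \emph{Symmetry, Representations, and Invariants}. Graduate Texts in Mathematics 255, Springer, 2009.

\bibitem[How95]{How95} R.~Howe. Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond. In \emph{The Schur Lectures (1992)}, Israel Math. Conf. Proc. 8 (1995), 1--182.

\bibitem[Kem76]{Kem76} G.~R.~Kempf. On the collapsing of homogeneous bundles. \emph{Invent. Math.} 37 (1976), 229--239.

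\bibitem[KL22]{KL22} R.~Kinser and A.~C.~L\H{o}rincz. Representation varieties of algebras with nodes. \emph{J. Inst. Math. Jussieu} 21 (2022), 2215--2245.

\bibitem[Lic82]{Lic82} W.~Lichtenstein. A system of quadrics describing the orbit of the highest weight vector. \emph{Proc. Amer. Math. Soc.} 84 (1982), 605--608.

\bibitem[LO13]{LO13} J.~M.~Landsberg and G.~Ottaviani. Equations for secant varieties of Veronese and other varieties. \emph{Ann. Mat. Pura Appl.} 192 (2013), 569--606. arXiv:1111.4567.

\bibitem[L\H{o}r23]{Lor23} A.~C.~L\H{o}rincz. On the collapsing of homogeneous bundles in arbitrary characteristic. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 56 (2023). arXiv:2008.08270.

\bibitem[LW07a]{LW07a} J.~M.~Landsberg and J.~Weyman. On the ideals and singularities of secant varieties of Segre varieties. \emph{Bull. Lond. Math. Soc.} 39 (2007), 685--697. arXiv:math/0601452.

\bibitem[LW07b]{LW07b} J.~M.~Landsberg and J.~Weyman. On tangential varieties of rational homogeneous varieties. \emph{J. Lond. Math. Soc.} 76 (2007), 513--530. arXiv:math/0509388.

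\bibitem[Mac95]{Mac95} I.~G.~Macdonald. \emph{Symmetric Functions and Hall Polynomials}. Second edition, Oxford University Press, 1995.

\bibitem[Por96]{Por96} O.~Porras. Rank varieties and their resolutions. \emph{J. Algebra} 186 (1996), 677--723.

\bibitem[TT94]{TT94} A.~Trautman and K.~Trautman. Generalized pure spinors. \emph{J. Geom. Phys.} 15 (1994), 1--22.

\bibitem[Wey03]{Wey03} J.~Weyman. \emph{Cohomology of Vector Bundles and Syzygies}. Cambridge Tracts in Mathematics 149, Cambridge University Press, 2003.

\end{thebibliography}
\end{document}
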